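\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,a4wide}
\newtheorem{defi}{Definition}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{rem}[defi]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Pm}{\mathcal P^-}
\newcommand{\Pp}{\mathcal P^+}
\begin{document}
\title{Almost sure viability and Gromov's conjecture\\ on mean convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Gromov's conjecture that a domain of $\R^n$ with mean curvature at least $n-1$ can be mapped into an $(n-2)$-dimensional subset of itself by moving each point a bounded distance. The analogous statement holds for uniformly $p$-convex domains. For $n\ge5$ any distance larger than $2$ suffices. If the image may leave the domain, any distance larger than $1$ suffices, and this is sharp. The main tool is a converse Lyapunov theorem for the almost sure viability of controlled diffusions.
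\end{abstract}

\section{Introduction}

In this paper we apply the Lyapunov theory of almost sure viability to smooth domains of $\R^n$ whose boundary satisfies
\begin{equation}\label{pc}
\kappa_1+\dots+\kappa_p\ge p .
\end{equation}
A \emph{smooth domain} is a closed set $X\ne\R^n$, possibly unbounded, which is a smooth $n$-manifold with boundary. Its principal curvatures $\kappa_1\le\dots\le\kappa_{n-1}$ are normalized to be $1$ for the unit ball, and $H$ is their sum. For $p=n-1$, condition (\ref{pc}) reads $H\ge n-1$. Such a domain contains no ball of radius larger than $1$. Gromov \cite{G1} conjectured that it is thin in a second direction as well (see also \cite{WZ}):

\begin{quote}
\emph{If $H\ge n-1$, there is a continuous map $R:X\to X$ whose image has dimension at most $n-2$ and such that $|R(x)-x|\le c_n$ for all $x$, with $c_n$ depending only on $n$.}
\end{quote}
The best constant is expected to be $c_n=1$.

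We prove the conjecture in every dimension. More generally, under (\ref{pc}) we deform $X$ within itself into a polyhedron of dimension $p-1$, with bounded displacement (Theorem \ref{main}). We also settle a graded form of the question \cite{G2}: if $H\ge m+\eps$, the centres of the unit balls contained in $X$ form a set of macroscopic dimension at most $n-m-2$ (Theorem \ref{graded}). Finally, for $n\ge5$ and $H\ge n-1$, we obtain the constant $2+\eps$ for maps into $X$ and the optimal constant $1+\eps$ for maps into $\R^n$ (Theorem \ref{sharp}). So $c_n$ can be taken independent of $n$. We do not reach the value $1$ for maps into $X$, and all our bounds concern the Euclidean distance rather than the length distance of $X$.

The method comes from the converse Lyapunov theorem of Cesaroni \cite{Ce}, from which we take two ideas. First, the states from which a constraint can be respected with probability one form the zero set of a discounted value function. Second, this set satisfies an infinitesimal condition in which only diffusions \emph{tangent} to it are allowed, as in the viability theorem of Bardi and Jensen \cite{BJ}. We apply them to martingales that diffuse in $p$ directions. The tangency constraint lets us show that (\ref{pc}) excludes viable sets of radius larger than $2$. The value function is then a Lyapunov function with bounded support. Its sublevel sets change only by handles of index at most $p-1$, so we can dismantle $X$ one region at a time.

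We now mention the closest earlier work. Sha \cite{Sh} and Wu \cite{Wu} proved that compact $p$-convex domains have the homotopy type of complexes of dimension at most $p-1$, with no bound on the displacement. Harvey and Lawson \cite{HL} developed the corresponding potential theory. Wang and Zhu \cite{WZ} bounded the Urysohn $1$-width, in the length distance, of three-manifolds with nonnegative Ricci curvature and uniformly mean convex boundary. Width bounds under positive scalar curvature, such as \cite{LM}, bear on the problem through doubling. They give maps to abstract polyhedra of codimension two, rather than self-maps or higher codimension. To our knowledge the conjecture was open for $n\ge4$. The link between almost sure control and mean curvature goes back to work on stochastic targets, see \cite{ST}.

Section 2 introduces the control system and the class of sets we consider. In Section 3 we define Lyapunov functions and derive their topological effect. Section 4 deals with viable sets. Section 5 contains the converse Lyapunov theorem and the proof of the conjecture. In Section 6 we treat the graded version and the constants.

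\section{Controlled martingales and uniformly $p$-convex sets}

Fix $1\le p\le n-1$. We consider the controlled equation in $\R^n$
\[
(CSDE)\qquad d\xi_t=\sqrt{2a_t}\,dB_t,\qquad a_t\in\mathcal A:=\{a=a^T:\ 0\le a\le I,\ \tr a=p\},
\]
where $B_t$ is an $n$-dimensional Brownian motion. The set $\mathcal A$ is the convex hull of the orthogonal projections of rank $p$. For a symmetric matrix $Y$,
\[
\Pm(Y):=\min_{a\in\mathcal A}\tr(aY),\qquad \Pp(Y):=\max_{a\in\mathcal A}\tr(aY)
\]
are the sums of its $p$ smallest and of its $p$ largest eigenvalues. We write $B(x,r)$ for an open ball. Polyhedra are locally finite in the open set that contains them.

\begin{defi}[uniformly $p$-convex set]\label{upc}
An open set $\Omega\ne\R^n$ is \emph{uniformly $p$-convex} if near each $y\in\partial\Omega$ there is a $C^2$ function $\psi$ such that

\noindent(i) $\psi<0$ in $\Omega$, $\psi(y)=0$, and $\nu:=D\psi(y)$ is a unit vector;

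\noindent(ii) the eigenvalues $\kappa_1\le\dots\le\kappa_{n-1}$ of $\II:=D^2\psi(y)|_{\nu^\perp}$ satisfy (\ref{pc}).
\end{defi}

The interior of a smooth domain satisfying (\ref{pc}) is an example. Condition (ii) says that $\tr(aD^2\psi(y))\ge p$ for every $a\in\mathcal A$ with $a\nu=0$. The hypersurface $\{\psi=0\}$ misses $\Omega$ and has a $C^2$ parametrization
\[
\sigma_y(w)=y+w-\tfrac12\II(w,w)\nu+o(|w|^2),\qquad w\in\nu^\perp .
\]
Hence, for $x=y-s\nu$ with $s>0$ and $v=w+t\nu$,
\begin{equation}\label{exp}
|\sigma_y(w)-(x+v)|=s-t-\tfrac12\II(w,w)+o(|v|^2).
\end{equation}

\begin{rem}\upshape\label{inr}
If a ball of radius $s$ contained in $\Omega$ has $y$ on its boundary, then $\nu$ is its outer normal and $\kappa_{n-1}\le1/s$. By (\ref{pc}), $\dist(\cdot,\R^n\setminus\Omega)\le1$.
\end{rem}

\section{Lyapunov functions}

A continuous function $g$ is \emph{$p$-plurisubharmonic} ($p$-psh) if $\Pm(D^2g)\ge0$ in the viscosity sense. Equivalently, $\tr(aD^2g)\ge0$ in the sense of distributions for each $a\in\mathcal A$ (see \cite{HL,Is}). The class is therefore stable under mollification, sums, and composition with increasing convex functions.

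\begin{defi}[barriers and Lyapunov functions]
Let $\Omega$ be open and let $O$ be bounded and open.

\noindent(i) A \emph{barrier} for $\Omega$ is a $p$-psh function in $\Omega$ which tends to $+\infty$ at each point of $\partial\Omega$.

\noindent(ii) A \emph{Lyapunov function} for $\Omega$ in $O$ is a continuous $W:\R^n\to[0,+\infty)$ which is $p$-psh in $\Omega$ and vanishes outside $O$.
\end{defi}

The next lemma is a version of a result in \cite{HL}.

\begin{lemma}\label{bar}
If $\Omega$ is uniformly $p$-convex and $d=\dist(\cdot,\R^n\setminus\Omega)$, then $-\log d$ is a barrier for $\Omega$.
\end{lemma}
\begin{proof}
Let $x\in\Omega$ and $s=d(x)$, and let $y\in\partial\Omega$ be a nearest point. By (\ref{exp}),
\[
-\log d(x+v)\ge-\log s+\frac ts+\frac{t^2}{2s^2}+\frac{\II(w,w)}{2s}+o(|v|^2).
\]
So a test function touching $-\log d$ from above at $x$ has Hessian at least a form with eigenvalues $\kappa_1/s\le\dots\le\kappa_{n-1}/s\le1/s^2$. The sum of the $p$ smallest is positive.
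\end{proof}

We call a set \emph{thin} if it lies in a countable union of $C^1$ submanifolds of dimension at most $n-p$. A Lyapunov function allows us to push thin sets out of the region where it is positive.

\begin{lemma}\label{sweep}
Let $\Omega$ have a barrier, let $W$ be a Lyapunov function for $\Omega$ in $O$, and let $\eps>0$. For every compact $C\subset\Omega\cap\overline O$ there is a compact $C'\subset\Omega\cap\overline O\cap\{W<\eps\}$ with the following property. If $\Gamma$ is thin, $\Gamma\cap\Omega$ is closed in $\Omega$, and $\Gamma\cap C'=\emptyset$, then $h(\Gamma)\cap C=\emptyset$ for some diffeomorphism $h$ which is joined to the identity by an isotopy with compact support in $\Omega\cap O$.
\end{lemma}
\begin{proof}
We may assume $C\neq\emptyset$. Let $g$ be a barrier, and put $m=\max_Cg$, $\delta=\eps/6$ and $b=\max W+\delta+1$. The set $L=\{x\in\Omega\cap\overline O:\ g(x)\le m+3\}$ is compact. Mollification gives smooth $p$-psh functions $\tilde g,\tilde W$ near $L$ with $|\tilde g-g|<1/2$ and $|\tilde W-W|<\delta$ on $L$. Adding a small multiple of $|x|^2$, we arrange that $\Pm(D^2\tilde W)>0$. Fix a regular value $s\in(m+1,m+2)$ of $\tilde g$, and for $k>0$ define
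\[
u=\tilde W+e^{k(\tilde g-s)},\qquad N=\{x\in L:\ u(x)\le b\}.
\]
Then $C\subset N$ and $\Pm(D^2u)>0$. For large $k$ we have $u>b+1$ on $L\cap\{g=m+3\}$.

Let $\lambda>0$ be a lower bound for the distance between $\{W\le\delta\}$ and $\{W\ge2\delta\}$. At a point of $N$ where $W\le2\delta$ and $u\ge4\delta$, the exponential term lies between $\delta$ and $b+\delta$. At such a point $|\tilde g-s|=O(1/k)$, so $|D\tilde g|$ is bounded away from zero, and $|Du|\ge k\delta|D\tilde g|-|D\tilde W|$. We fix $k$ so large that
\begin{equation}\label{steep}
|Du|>b/\lambda\quad\text{on } N\cap\{W\le2\delta,\ u\ge4\delta\}.
\end{equation}
These estimates persist when a small linear function is added to $\tilde W$, so we may assume that $u$ is a Morse function. Since $\Pm(D^2u)>0$, its critical points have index at most $p-1$. We set $C'=N\cap\{W\le5\delta\}$.

Choose a smooth $\theta\ge0$, compactly supported in $O$ and equal to $1$ on $\{W\ge\delta\}$. Choose a smooth $\zeta\ge0$ equal to $1$ on $(-\infty,b]$ and to $0$ on $[b+1,\infty)$. The field $\theta\,\zeta(u)Du$, extended by zero outside $L$, is smooth and compactly supported in $\Omega\cap O$. Let $\phi_t$ be its flow. The complement of $N$ is open and forward invariant.

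Suppose that $W(z)>5\delta$ and that the forward orbit of $z$ stays in $N$. Along this orbit $4\delta<u\le b$. It cannot reach $\{W\le\delta\}$, because by (\ref{steep}) crossing $\{\delta\le W\le2\delta\}$ would raise $u$ by more than $b$. It is therefore an orbit of $Du$, and converges to a critical point in $N\cap\{W\ge\delta\}$. Thus $z$ belongs to the union $\Sigma$ of the stable manifolds of these critical points, each of which has dimension at most $p-1$.

Now let $\Gamma$ be as in the statement. The compact set $\Gamma\cap N$ lies in $\{W>5\delta\}$. Take $\omega\in C_c^\infty(\Omega\cap O)$ equal to $1$ near it, and let $\tau(x)=x+\omega(x)v$. For small $v$, the map $\tau$ is a diffeomorphism isotopic to the identity, and
\[
\tau(\Gamma)\cap N\subset(\Gamma+v)\cap\{W>5\delta\}.
\]
The set of differences $\Sigma-\Gamma$ is Lebesgue null, because $(p-1)+(n-p)<n$. We may therefore choose $v$ so that $\Gamma+v$ misses $\Sigma$. Then every point of $\tau(\Gamma)\cap N$ leaves $N$ under the flow. By compactness, $h=\phi_T\circ\tau$ satisfies $h(\Gamma)\cap N=\emptyset$ for large $T$.
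\end{proof}

\section{Viability properties of uniformly $p$-convex sets}

\begin{defi}[viable set]
A closed set $Z$ is \emph{viable} in the open set $O$ if $\Pp(D^2\varphi(x))\ge0$ whenever $\varphi$ is $C^2$ and $\varphi|_Z$ has a local minimum at $x\in Z\cap O$. The \emph{viability radius} $\rho(K)$ of a closed set $K$ is the supremum of the $r$ for which there are a closed $Z\subset K$ and a point $x\in Z$ such that $Z$ is viable in $B(x,r)$.
\end{defi}

This is the condition of Bardi and Jensen \cite{BJ} for the existence of trajectories of $(CSDE)$ that stay in $Z$ almost surely. Thus $\rho(K)$ measures how far the controller can travel inside $K$ in the worst case. We shall use only the geometric formulation, which also defines the $(p,0)$-sets of White \cite{Wh}.

The diffusion can always be chosen tangent: at $x$ as in the definition,
\begin{equation}\label{nag}
\exists\,a\in\mathcal A:\qquad aD\varphi(x)=0,\qquad \tr(aD^2\varphi(x))\ge0 .
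\end{equation}
Indeed, the test function $\varphi-j(\varphi-\varphi(x))^2$ gives $a_j\in\mathcal A$ with $\tr(a_jD^2\varphi)\ge2j\,a_jD\varphi\cdot D\varphi$ at $x$. Any limit point of $(a_j)$ satisfies (\ref{nag}).

We compare a viable set with the boundary by means of a reflection coupling, a device we borrow from \cite{LR}. For distinct $x,y\in B(0,1)$ put
\[
\ell=|x-y|,\quad \alpha=1-|x|^2,\quad\beta=1-|y|^2,\quad
\Phi(x,y)=\log\frac{\ell}{\sqrt{\alpha\beta}},\quad \Lambda=\sqrt{1+\frac{\alpha\beta}{\ell^2}} .
\]
The function $\Phi$ is an increasing function of the hyperbolic distance. Let $S$ be the linear reflection in $(x-y)^\perp$.

\begin{lemma}\label{two}
(i) We have $S(\alpha D_x\Phi)=\beta D_y\Phi$, and both vectors have length $\Lambda$.

\noindent(ii) If $v\perp D_x\Phi$, then
$\frac{d^2}{ds^2}\Phi(x+sv,y+sSv)\big|_{s=0}=\big(\frac1\alpha+\frac1\beta\big)|v|^2$.

\noindent(iii) We have $\beta/\alpha\le(\Lambda+1)/(\Lambda-1)$.
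\end{lemma}
\begin{proof}
Let $z=x-y$. Then $\alpha D_x\Phi=x+\alpha z/\ell^2$, $\beta D_y\Phi=y-\beta z/\ell^2$, and $2x\cdot z=\ell^2+\beta-\alpha$. Substitution gives (i).

For (ii), let $t=v\cdot z/\ell$, so that $v-Sv=2tz/\ell$. The second derivative is
\[
-\frac{4t^2}{\ell^2}+\frac{|v|^2}\alpha+\frac{2(x\cdot v)^2}{\alpha^2}+\frac{|v|^2}\beta+\frac{2(y\cdot Sv)^2}{\beta^2}.
\]
From $v\perp D_x\Phi$ and $Sv\perp D_y\Phi$ we get $x\cdot v/\alpha=y\cdot Sv/\beta=-t/\ell$. So the terms in $t^2$ cancel.

For (iii), the bound $|\alpha-\beta|\le2\ell$ gives $\Lambda^2(\beta-\alpha)^2\le(\beta-\alpha)^2+4\alpha\beta=(\alpha+\beta)^2$.
\end{proof}

\begin{teo}[Viability radius]\label{radius}
If $\Omega$ is uniformly $p$-convex, then $\rho(\overline\Omega)\le2$.
\end{teo}
\begin{proof}
Suppose that $Z\subset\overline\Omega$ contains $0$ and is viable in a neighbourhood of $\overline{B(0,r)}$, with $r>2$. Rescale this ball to $B=B(0,1)$. The right side of (\ref{pc}) becomes $pr$, and by Remark \ref{inr} there is $y_0\notin\Omega$ with $|y_0|\le1/r$.

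The set $Z$ has no point $y\in\partial\Omega\cap\overline B$, for otherwise (\ref{nag}) with $\varphi=-\psi$ would contradict Definition \ref{upc}. So $Z\cap\overline B$ and $\overline B\setminus\Omega$ are disjoint compact sets. Consequently $\Phi$ attains its minimum over $(Z\cap B)\times(B\setminus\Omega)$, say at $(x,y)$. Comparison with $(0,y_0)$ gives $\Lambda\ge1/|y_0|\ge r$.

The set $\{\Phi(x,\cdot)<\Phi(x,y)\}$ lies in $\Omega$. Hence $y\in\partial\Omega$, and $D_y\Phi=(\Lambda/\beta)\nu$ in the notation of Definition \ref{upc}. Let $\Pi$ be the projection onto $\nu^\perp$, and define
\[
\varphi(x+v)=\Phi\big(x+v,\ \sigma_y(\Pi Sv)\big).
\]
Then $\varphi|_Z$ has a local minimum at $x$, and $D\varphi(x)=D_x\Phi$. For $v\perp D_x\Phi$ we have $Sv\perp\nu$, and Lemma \ref{two} gives
\[
D^2\varphi(x)(v,v)=\Big(\frac1\alpha+\frac1\beta\Big)|v|^2-\frac\Lambda\beta\,\II(Sv,Sv).
\]
Take $a$ as in (\ref{nag}). The matrix $SaS$ belongs to $\mathcal A$ and annihilates $\nu$, so
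\[
0\le p\Big(\frac1\alpha+\frac1\beta-\frac{\Lambda r}\beta\Big).
\]
By Lemma \ref{two}(iii), $\Lambda r\le1+\beta/\alpha\le2\Lambda/(\Lambda-1)$, that is, $r(\Lambda-1)\le2$. This is impossible for $\Lambda\ge r>2$.
\end{proof}

\section{Converse Lyapunov theorem and Gromov's conjecture}

We now turn the absence of large viable sets into a Lyapunov function. The construction follows the use of a penalized value function in \cite{Ce}.

\begin{teo}[Converse Lyapunov theorem]\label{conv}
Let $\Omega\ne\emptyset$ be open, let $O$ be bounded and open, and let $\eta=\dist(\cdot,\R^n\setminus O)$. There is a Lyapunov function $W$ for $\Omega$ in $O$ which is positive wherever $\eta>\rho(\overline\Omega)$.
\end{teo}
\begin{proof}
Put $f=\eta\,\dist(\cdot,\overline\Omega)$. Both $\eta$ and $f$ are bounded and Lipschitz continuous. We slow the system down to $d\xi_t=\eta(\xi_t)\sqrt{2a_t}\,dB_t$ and define
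\[
W(x)=\inf_{a_\cdot}\ \mathbf E_x\int_0^{+\infty}e^{-t}f(\xi_t)\,dt\ \ge0 .
\]
By the standard theory \cite{Li,FS}, $W$ is a bounded continuous viscosity solution of
\begin{equation}\label{hjb}
W-\eta^2\,\Pm(D^2W)=f\quad\text{in }\R^n .
\end{equation}
Points outside $O$ are equilibria with zero cost, so $W$ vanishes there.

Let $\varphi$ touch $W$ from above at $x\in\Omega$. If $x\in O$, then (\ref{hjb}) gives $\eta^2\Pm(D^2\varphi)\ge W\ge0$ at $x$. If $x\notin O$, then $\varphi$ has a local minimum at $x$. In both cases $\Pm(D^2\varphi(x))\ge0$, so $W$ is a Lyapunov function.

Let $Z$ be the closure of $\{W=0\}\cap O$. At $x\in Z\cap O$ the zero function touches $W$ from below, so $f(x)=0$. Hence $Z\subset\overline\Omega$.

We check that $Z$ is viable in $O$. Let $\varphi|_Z$ have a local minimum at $x\in O$. After adding $|\cdot-x|^4$ we may assume that the minimum is strict. Then $jW+\varphi$ has local minima $x_j\to x$ with $jW(x_j)\to0$. Testing (\ref{hjb}) with $-\varphi/j$ gives
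\[
jW(x_j)+\eta(x_j)^2\,\Pp(D^2\varphi(x_j))\ge0 ,
\]
and in the limit $\Pp(D^2\varphi(x))\ge0$.

If $x\in O$ and $W(x)=0$, then $x\in Z$ and $Z$ is viable in $B(x,\eta(x))$. Therefore $\eta(x)\le\rho(\overline\Omega)$.
\end{proof}

We shall use an elementary fact about triangulations. Triangulate an open set $U\subset\R^n$ by rectilinear simplices. Let $\Gamma$ be the $(n-p)$-skeleton, and let $P$ be the union of the simplices of the barycentric subdivision that miss $\Gamma$. Then $P$ is a polyhedron of dimension $p-1$, and $U\setminus\Gamma$ deformation retracts onto $P$ with every point remaining in its simplex. We call this the \emph{dual retraction}.

\begin{teo}[Gromov's conjecture]\label{main}
Let $c_n=5(n+1)^2\sqrt n$.

\noindent(i) Let $\Omega$ be uniformly $p$-convex, and let $C\subset\Omega$ be closed in $\R^n$. There is a homotopy $R_t:C\to\Omega$, starting from the inclusion, such that $|R_t(x)-x|\le c_n-1$ and $R_1(C)$ lies in a polyhedron of dimension $p-1$.

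\noindent(ii) Let $X$ be a smooth domain satisfying (\ref{pc}). There is a homotopy $R_t:X\to X$, starting from the identity, such that $|R_t(x)-x|\le c_n$ and $R_1(X)$ lies in a polyhedron of dimension $p-1$ contained in $X$.
\end{teo}
\begin{proof}
We begin with (i). We use the colouring by $n+1$ families of cubes that is familiar from asymptotic dimension. For $j=0,\dots,n$, the cubes of colour $j$ are
\[
Q=5j(1,\dots,1)+5(n+1)k+[0,5n]^n,\qquad k\in\mathbb Z^n .
\]
Each coordinate of a point excludes at most one colour, so these cubes cover $\R^n$. To $Q$ we associate the concentric open cube $O$ of side $5n+9/2$, and we denote by $\mathcal O_j$ the family of those of colour $j$. The members of $\mathcal O_j$ have disjoint closures. Theorems \ref{radius} and \ref{conv} give a Lyapunov function $W_O$ for $\Omega$ in $O$ with $\eps_O:=\min_QW_O>0$.

Set $\Omega_0=\Omega$ and
\[
\Omega_{j+1}=\{x\in\Omega_j:\ W_O(x)<\eps_O\ \text{ for all }O\in\mathcal O_j\}.
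\]
These sets are open, and $\Omega_{n+1}=\emptyset$. By Lemma \ref{bar}, $\Omega_0$ has a barrier. If $g_j$ is a barrier for $\Omega_j$, then the locally finite sum
\[
g_j-\sum_{O\in\mathcal O_j}\log(1-W_O/\eps_O)
\]
is a barrier for $\Omega_{j+1}$.

Next we define closed sets $C_j\subset\Omega_j$, starting from $C_0=C$. For $O\in\mathcal O_j$, let $C'_O$ be the compact set that Lemma \ref{sweep} associates with $\Omega_j$, $W_O$, $\eps_O$ and $C_j\cap\overline O$. Put
\[
C_{j+1}=\Big(C_j\setminus\bigcup_{O\in\mathcal O_j}O\Big)\cup\bigcup_{O\in\mathcal O_j}C'_O .
\]
This set is closed and contained in $\Omega_{j+1}$. In particular $C_{n+1}=\emptyset$.

Let $\Gamma$ be the $(n-p)$-skeleton of a triangulation of $\Omega$ with simplices of diameter less than $1$. It is thin and closed in $\Omega$, and $\Gamma_{n+1}:=\Gamma$ misses $C_{n+1}$. Suppose that $\Gamma_{j+1}$ is thin, closed in $\Omega$, and misses $C_{j+1}$. Apply Lemma \ref{sweep} in all the cubes $O\in\mathcal O_j$ at once. We obtain a diffeomorphism $h_j$ of $\Omega$ such that $\Gamma_j:=h_j(\Gamma_{j+1})$ misses $C_j$. The isotopy from the identity to $h_j$ preserves each $O\in\mathcal O_j$ and fixes all other points.

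Thus $h=h_0\circ\dots\circ h_n$ satisfies $h^{-1}(C)\cap\Gamma=\emptyset$. It is joined to the identity by an isotopy of $\Omega$ with displacement at most $(n+1)(5n+9/2)\sqrt n\le c_n-2$. The inverse isotopy, followed by the dual retraction, is the required homotopy.

To prove (ii), push $X$ along a collar of variable width less than $1$ into a closed subset $C$ of its interior, and apply (i).
\end{proof}

The case $p=n-1$ of (ii) is the conjecture. The dimension $p-1$ cannot be lowered, as is shown by the product of $\R^{p-1}$ with an $(n-p+1)$-dimensional ball of radius $1/p$.

\section{Extensions}

Definition \ref{upc} allows nonsmooth boundaries. This yields the graded version.

\begin{teo}\label{graded}
Let $X$ be a smooth domain with $H\ge m+\eps$, where $m\in\{0,\dots,n-2\}$ and $\eps>0$. Then $\{x\in X:\dist(x,\partial X)\ge1\}$ can be mapped continuously into a polyhedron of dimension $n-m-2$ contained in $X$, with displacement at most $2nc_n/\eps$.
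\end{teo}
\begin{proof}
Let $p=n-1-m$. Choose $s\in(0,1)$ with $m/s\le m+\eps/2$, and put $\Omega=\{x\in X:\dist(x,\partial X)>s\}$. Given $x\in\partial\Omega$, let $y\in\partial X$ be a nearest point. The curvatures of $\partial X$ at $y$ are at most $1/s$, so the $p$ smallest have sum at least $\eps/2$. With $\sigma_y$ parametrizing $\partial X$, the function
\[
\psi(x+v)=s-|\sigma_y(w)-(x+v)|
\]
is negative in $\Omega$. By (\ref{exp}) it equals $t+\frac12\II(w,w)+o(|v|^2)$. Hence the dilation of $\Omega$ by the factor $\eps/(2p)$ is uniformly $p$-convex, and Theorem \ref{main}(i) applies.
\end{proof}

We turn to the constants for $p=n-1$. In Theorem \ref{main} the displacements of $n+1$ steps add up. For $n\ge5$ this can be avoided, because $\Gamma$ is a graph and the tracks along which it moves can be made disjoint.

We first need a localized form of the argument of Frankel and Lawson \cite{La}. It is analogous to the two-piece property of Ros \cite{Ro}.

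\begin{lemma}\label{path}
Let $X$ be a smooth domain with $H\ge n-1$, let $1\le r<r'$, and let $x_0\in\R^n$. Every path in $X\cap B(x_0,r)$ with endpoints on $\partial X$ is homotopic in $X\cap B(x_0,r')$, with fixed endpoints, to a path in $\partial X$.
\end{lemma}
\begin{proof}
Rescale $B(x_0,r)$ to the unit ball $B$, so that $H\ge(n-1)r$. Call a path \emph{essential} if the conclusion fails for it, and suppose that essential paths exist. By the local product structure of $X$ near $\partial X\cap\overline B$, their Euclidean diameters are bounded below. Hence essential paths of bounded hyperbolic length remain in a compact subset of $B$. Uniformly close paths in such a subset are homotopic with endpoints moving in $\partial X$. By the Arzel\`a--Ascoli theorem there is thus an essential path $\gamma$ of least hyperbolic length.

If $\gamma$ met $\partial X$ between its endpoints, one of its two parts would be essential and shorter. So $\gamma$ is a hyperbolic geodesic through the interior of $X$. By minimality it meets $\partial X$ orthogonally at its endpoints $x\ne y$. Geodesics joining nearby points of $\partial X$ then lie in $X$ and are essential. Therefore $\Phi$ has a local minimum on $\partial X\times\partial X$ at $(x,y)$, and $D_x\Phi$ and $D_y\Phi$ point along the outer normals.

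Differentiate $\Phi(\sigma_x(sv),\sigma_y(sSv))$ twice at $s=0$, and sum over an orthonormal basis of vectors $v$ tangent to $\partial X$ at $x$. Lemma \ref{two} gives
\[
0\le(n-1)(1-\Lambda r)\Big(\frac1\alpha+\frac1\beta\Big).
\]
This is false, since $\Lambda>1$ and $r\ge1$.
\end{proof}

The second ingredient is a simple case of radial engulfing, in the manner of Bing \cite{Bi}. Its proof uses two standard facts of piecewise linear topology (see \cite{RS,Ru}).

\emph{General position.} A proper map of a $2$-dimensional polyhedron into an open set $M\subset\R^n$, $n\ge5$, can be approximated by proper PL embeddings. The approximation can be kept unchanged on a closed subpolyhedron on which the map is already a PL embedding.

\emph{Elementary engulfing.} Suppose that an open set $U\subset M$ contains a closed subpolyhedron $K$, and that a PL $k$-ball $\Delta\subset M$ meets $K$ exactly in a $(k-1)$-ball of $\partial\Delta$. Then $h(U)\supset K\cup\Delta$ for some homeomorphism $h$ that fixes $K$ and is supported in any prescribed neighbourhood of $\Delta$.

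\begin{lemma}\label{engulf}
Let $n\ge5$ and $I=[0,1]$. Let $M\subset\R^n$ be open, let $C$ be closed in $M$, and let $\Gamma$ be the $1$-skeleton of a triangulation of $M$. Let $F:\Gamma\times I\to M$ be a proper map such that, for all $x\in\Gamma$,
\[
F(x,0)=x,\qquad F(x,1)\notin C,\qquad \operatorname{diam}F(\{x\}\times I)<\delta .
\]
Then there is a homeomorphism $h$ of $M$ with $h(C)\cap\Gamma=\emptyset$ and $|h(x)-x|<\delta$ for all $x\in M$.
\end{lemma}
\begin{proof}
By general position we may assume that $F$ is a PL embedding. Subdivide $\Gamma$ so that each square $F(e\times I)$, where $e$ is an edge, has diameter less than $\delta$. Choose a locally finite family of neighbourhoods $N_e$ of these squares, of diameter less than $\delta$. Choose disjoint neighbourhoods $N_v$ of the arcs $F(\{v\}\times I)$, where $v$ is a vertex. We can arrange that $N_v\subset N_e$ if $v\in e$, and that $N_v\cap N_e=\emptyset$ otherwise.

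The set $U=M\setminus C$ contains $F(\Gamma\times\{1\})$. Engulfing all the arcs gives $h_1$, supported in $\bigcup N_v$, such that $h_1(U)$ contains the top and the two sides of every square. The part of a square not yet covered lies in a smaller square $F(e'\times[0,t_e])$, where $e'$ is a closed segment interior to $e$ and $t_e<1$. We choose it so large that $h_1(U)$ contains the closure of the rest of $F(e\times I)$. The smaller squares are pairwise disjoint. Engulfing them within disjoint neighbourhoods contained in the sets $N_e$ gives $h_2$ with $h_2h_1(U)\supset\Gamma$.

So $h=h_2h_1$ maps $C$ off $\Gamma$. If $h(x)\ne x$, then $x$ and $h(x)$ lie in a common $N_e$.
\end{proof}

\begin{teo}\label{sharp}
Let $n\ge5$, let $X$ be a smooth domain with $H\ge n-1$, and let $\eps>0$.

\noindent(i) There is a continuous $R:X\to X$ with $\dim R(X)\le n-2$ and $|R(x)-x|<2+\eps$.

\noindent(ii) There is a continuous $R:X\to\R^n$ with $\dim R(X)\le n-2$ and $|R(x)-x|<1+\eps$. The constant $1$ is optimal.
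\end{teo}
\begin{proof}
Let $\delta=\eps/8$. For (ii) take $M=\R^n$. For (i) let $M$ be the union of $X$ and an open outer collar, so thin that a diffeomorphism of $M$ onto the interior of $X$ moves points by less than $\delta$. Triangulate $M$ with simplices of diameter less than $\delta$, and let $\Gamma$ be the $1$-skeleton. We construct a homotopy $F:\Gamma\times I\to M$ that moves $\Gamma$ off $X$.

Vertices and edges disjoint from $X$ stay fixed. A vertex $v\in X$ moves along the normal segment to a nearest boundary point, and slightly beyond it into $M\setminus X$. By Remark \ref{inr} this track can be taken shorter than $1+\delta$.

Now let $e=[v,w]$ be an edge meeting $X$. Together with the tracks of $v$ and $w$, it forms a path in $M\cap B(v,1+2\delta)$ with endpoints outside $X$. After a small perturbation the path is transverse to $\partial X$, so it has finitely many subarcs in $X$. Deform these into $\partial X$ by Lemma \ref{path}, and then push slightly outwards. This extends $F$ to $e\times I$, with values in $M\cap B(v,1+3\delta)$ and with $F(e\times\{1\})\cap X=\emptyset$. A bounded set meets only finitely many of the edges that meet $X$, so $F$ is proper.

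For (i), the tracks of $F$ have diameter less than $2+6\delta$. Apply Lemma \ref{engulf} with $C=X$, then the dual retraction, and then the diffeomorphism of $M$ into $X$. The total displacement is less than $2+8\delta$.

For (ii), replace $F$ by the linear homotopy between $x$ and $F(x,1)$, whose tracks are shorter than $1+4\delta$. Lemma \ref{engulf} and the dual retraction give a displacement less than $1+5\delta$. Finally, suppose that a continuous map moves the points of the closed unit ball by at most $c<1$. By degree theory its image contains $B(0,1-c)$, and so it has dimension $n$.
\end{proof}

\begin{rem}\upshape
Theorem \ref{main} gives $c_n\le250$ for $n\le4$. Together with Theorem \ref{sharp}, this shows that the conjecture holds with a single constant in all dimensions.
\end{rem}

\end{document}
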